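\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{statement}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\BB}{\mathfrak B}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
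\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Conv}{\mathrm{Conv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spe}{\mathrm{sp}}

\begin{document}

\title{$K$-theoretic geometric Satake and characters of tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the convolution category in the equivariant $K$-theory of the affine Grassmannian with a category built from tilting modules for the quantum group. The equivalence is monoidal, is defined over $\Z[v^{\pm1}]$, and holds in every Lie type. Its restriction to minuscule objects is the equivalence conjectured by Cautis and Kamnitzer, and proved by them for $SL_n$.

We deduce a formula for the characters of indecomposable tilting modules. It is valid over every field and for every value of the quantum parameter, with no restriction on the characteristic or on the order of the root of unity.
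\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a simple, simply-connected complex algebraic group, and let $\Gr$ be the affine Grassmannian attached to it in Section~\ref{S:geom}. This is a twisted affine Grassmannian when $G$ is not simply-laced. Lam, Schilling and Shimozono \cite{LSS} used restriction to fixed points to carry Peterson's description of the homology of the affine Grassmannian over to $K$-theory. In homology, that description is one part of the equivariant geometric Satake equivalence \cite{BF}. The first main result of this paper is the whole equivalence in $K$-theory, with integer coefficients. The second is a character formula for tilting modules of quantum groups over an arbitrary field.

\subsection{Convolution in $K$-theory}
Let $\hat G=G\times\C^*$, where the second factor rotates loops. Its representation ring is an algebra over $A=\Z[v^{\pm1}]$, where $v$ is a fixed root of the quantum parameter $q$. The objects of the category $\Conv$ are smooth projective varieties with an equivariant map to $\Gr$, such as Bott--Samelson varieties and twisted products of minuscule orbits. Its morphisms are
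\[
\Hom(Y,Y')=K^{\hat G}(Y\times_{\Gr}Y'),
\]
composed by convolution.

\subsection{Quantum Harish-Chandra bimodules}
Let $U_A$ be Lusztig's quantum group for $G$, and $O_A$ the reflection equation algebra, which deforms the ring of functions on $G$ with its conjugation action. Let $\HH$ be the category of equivariant $O_A$-modules of the form $V\otimes O_A$, with $V$ a tilting module. We prove (Theorem~\ref{T:main}):

\begin{statement}
The categories $\Conv$ and $\HH$ have $A$-linearly and monoidally equivalent additive Karoubi envelopes. A twisted product of minuscule orbits corresponds to the tensor product of the corresponding minuscule representations.
\end{statement}

\subsection{Tilting characters}
Fix a field $k$ and a homomorphism $A\to k$. Let $T_k(\la)$ be the indecomposable tilting module for $U_k$ of highest weight $\la$. Complete the torus-equivariant $K$-theory of a Bott--Samelson variety for $\la$ at the $k$-point $q^{2\rho}$ of the torus. Under its convolution algebra it breaks into indecomposable summands. Up to isomorphism, exactly one of them has a nonzero part over the fixed point $\la$. Let $m_{\nu\la}$ be its rank over the fixed point $\nu$, and let $\chi(\nu)$ be given by Weyl's character formula. We prove (Theorem~\ref{T:char}):

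\begin{statement}
For every $k$, every value of $v$ and every dominant $\la$, we have $\ch T_k(\la)=\sum_{\nu}m_{\nu\la}\,\chi(\nu)$.
\end{statement}

For $k=\C$ the $m_{\nu\la}$ are dimensions of stalks of intersection cohomology complexes (Corollary~\ref{C:zero}). In positive characteristic they form a $K$-theoretic analogue of the $p$-canonical basis. As with that basis, we give no closed formula for them.

\subsection{GKM lattices}
Both categories are embedded in bimodules over the representation ring of $\hat G$. The common image is described by divisibility conditions on the GKM graph of $\Gr$. The main difficulty is to verify these conditions for tilting modules over $A$. A vanishing theorem reduces this to primes of height at most two. There either $v$ is generic or only one root is involved, and the second case is the Schubert calculus of $\widehat{SL}_2$.

\subsection{Related work}
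Cautis and Kamnitzer \cite{CK} conjectured the equivalence for minuscule objects and proved it for $SL_n$, using webs. Elias \cite{El} gave a bimodule version of quantum Satake in type $A$. Eberhardt \cite{Eb} related $K$-theoretic correspondences to Soergel bimodules, and Section~\ref{S:geom} is a result of that kind. The ring $K^{\hat G}(\Gr)$ was computed in \cite{BFM}.

Soergel's character formula \cite{So} treats $k=\C$, with restrictions on the root of unity that come from the Kazhdan--Lusztig equivalence. For $q=1$, tilting modules correspond to parity sheaves on $\Gr$ in good characteristic \cite{JMW,MR}, and this can fail in bad characteristic. In $K$-theory there are no exceptional primes. Riche and Williamson \cite{RW} proved a different formula for $q=1$ in all characteristics. We know of no earlier formula that covers all types, fields and roots of unity.

Several tools are borrowed. The use of Whittaker reduction and of checks in codimension one comes from \cite{BF,GR}, and the quantum Whittaker character from Sevostyanov \cite{Se}. Our Weyl group action is built like the dynamical Weyl group of \cite{EV}. Section~\ref{S:lat} adapts the moment graph theory of Braden--MacPherson and Fiebig \cite{BM,Fi}. The passage from Harish-Chandra bimodules to tilting characters follows the idea of Bezrukavnikov and Riche \cite{BR}.

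\subsection*{Organization}
Section~\ref{S:lat} defines the target category of bimodules, and Section~\ref{S:geom} identifies $\Conv$ with it. Section~\ref{S:W} constructs a monoidal functor from $\HH$ to bimodules. We show in Section~\ref{S:ff} that it is fully faithful, and in Section~\ref{S:std} that it has the right image. Section~\ref{S:main} contains the two main theorems.

\section{Lattices on the GKM graph}\label{S:lat}

\subsection{Notation}
Let $P\supset Q$ be the weight and root lattices of $G$, with simple roots $\al_i$, fundamental weights $\omega_i$, and Weyl group $W$. Let $W_\la$ be the stabilizer of $\la$. Normalize the invariant form so that short roots have square length $2$, and put $q_\al=q^{(\al,\al)/2}$. The exponents of $q$ that occur below have bounded denominators. We fix a root $v$ of $q$ that clears them, and set
\[
A=\Z[v^{\pm1}],\qquad R=A[P],\qquad Z=R^W,\qquad \F=\operatorname{Frac}R.
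\]
By the Pittie--Steinberg theorem $R$ is free over $Z$. For $\la\in P$ let $\tau_\la$ be the automorphism $e^\gamma\mapsto q^{2(\la,\gamma)}e^\gamma$ of $R$. The restrictions $\tau_\la|_Z$ are distinct.

Join two distinct weights by an edge if $\la-\mu\in\Z\al$ for a root $\al$. Give this edge the \emph{label}
\[
a_{\la\mu}=1-q^{(\la+\mu,\al)}e^\al,
\]
which is well defined up to a unit. For a prime $\p\subset R$, a \emph{$\p$-edge} is an edge whose label lies in $\p$. Labels are squarefree, and the labels at a vertex are pairwise coprime. So if $\p$ has height one, the $\p$-edges are disjoint, and there are none when $\p\cap A\neq0$.

Fix a generic dominant $\ve\in P\otimes\mathbb R$. Choose a total order $\prec$ on $P$ in which the $W$-orbits are intervals, listed by increasing length, and each orbit is ordered by $(\cdot,\ve)$. If $\la-\mu$ is a positive multiple of a root $\al$, then
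\begin{equation}\label{E:orient}
\la\prec\mu\iff(\la+\mu,\al)<0,\ \text{ or }\ (\la+\mu,\al)=0\text{ and }(\al,\ve)<0.
\end{equation}
Let $e_\la$ be the product of the labels $a_{\la\mu}$ of the edges with $\mu\prec\la$.

\subsection{Standard lattices}
A \emph{lattice} is a finitely generated reflexive $R$-module $L$ with a grading $\F\otimes_R L=\bigoplus_{\la\in P}E_\la$ that satisfies the following condition.
\begin{enumerate}
\item[(GKM)] For each prime $\p$ of height one, $L_\p$ is stable under every function $\phi:P\to R_\p$ such that $\phi(\la)\equiv\phi(\mu)\bmod\p$ along $\p$-edges. Here $\phi$ acts on $E_\la$ by $\phi(\la)$.
\end{enumerate}
Morphisms are $R$-linear maps that respect the gradings. The dual $L^*=\Hom_R(L,R)$ is a lattice. By reflexivity, for any prime $\p$ the module $L_\p$ is the direct sum of its parts over the connected components of the graph of $\p$-edges.

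The \emph{stalk} $L^\la$ is the image of $L$ in $E_\la$, and the \emph{costalk} is $L^!_\la=L\cap E_\la$. Note that $(L^*)^!_\la=(L^\la)^*$. Put $L_{\preceq\la}=L\cap\bigoplus_{\mu\preceq\la}E_\mu$, and let $L_{[\la]}=L_{\preceq\la}/L_{\prec\la}$ be its image in $E_\la$.

\begin{definition}
A lattice is \emph{standard} if, for all $\la$, the module $L_{[\la]}$ is projective and $e_\la L_{[\la]}=L^!_\la$. It is \emph{bistandard} if $L$ and $L^*$ are standard. We use the same words over $R_\p$.
\end{definition}

\begin{lem}\label{L:crit}\mbox{}
\begin{enumerate}
\item If all costalks of $L$ are projective and $L_\p$ is standard for all $\p$ of height at most two, then $L$ is standard.
\item Suppose that the modules $(L_\p)_{[\la]}$ are projective when they are formed with some total order. Then they do not change if we use another total order that orients the $\p$-edges in the same way.
\item Let $0\to L'\to L\to L''\to0$ be an exact sequence of lattices, over $R$ or $R_\p$, that splits at all primes of height one. If $L'$ and $L''$ are standard, so is $L$.
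\end{enumerate}
\end{lem}
\begin{proof}
(1) By induction we may assume that $L_{\prec\la}$ is projective. We have $L_{[\la]}\subset e_\la^{-1}L^!_\la$, because this holds in height one and the right side is projective. Suppose that the quotient is nonzero, and localize at a minimal prime of its support. This prime has height at least three. Since $L_{\preceq\la}$ is reflexive, the depth lemma gives $\operatorname{depth}L_{[\la]}\ge2$. But a proper submodule of finite colength in a free module has depth one.

(2) On the support of $L$, the two orders are connected by exchanges of consecutive weights that are not joined by a $\p$-edge. The subquotient for two such weights is projective. By (GKM) it is the direct sum of its two graded parts, so the exchange has no effect.

(3) Lift an element of $L''_{\preceq\la}$ to $x\in L$. At each prime of height one, the part of $x$ in degrees $\succ\la$ lies in $L'/L'_{\preceq\la}$. This module is projective, so the same holds globally, and we can correct $x$ to lie in $L_{\preceq\la}$. Thus $L_{[\la]}$ is an extension of $L''_{[\la]}$ by $L'_{[\la]}$, and is projective. The equality $e_\la L_{[\la]}=L^!_\la$ of reflexive modules can be checked in height one.
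\end{proof}

\begin{lem}\label{L:lift}
Let $L,L'$ be standard, and suppose that the stalks of $L$ are projective. Every $R$-linear map $L^\la\to L'_{[\la]}$ is the $\la$-component of a morphism $\varphi:L\to L'$ that vanishes in degrees $\succ\la$.
\end{lem}
\begin{proof}
We construct the components by descending induction. Suppose that those in degrees $\succ\mu$ have been chosen, so that for each $x\in L$ some $x'\in L'$ agrees with $\varphi(x)$ in these degrees. Let $\delta(x)$ be the class of $x'_\mu$ in $E'_\mu/L'_{[\mu]}$. We need $\varphi_\mu:L^\mu\to E'_\mu$ with $\varphi_\mu(x_\mu)\in\delta(x)$. As $L^\mu$ is projective, it suffices to show that $x_\mu=0$ implies $\delta(x)=0$.

As $L'_{[\mu]}$ is reflexive, we may localize at a prime $\p$ of height one. If no $\p$-edge joins $\mu$ to a weight $\nu\succ\mu$, then $\delta=0$ by (GKM). Otherwise $x_\nu\in L^!_\nu\subset\p L^\nu$, because $e_\nu\in\p$. Hence $\varphi(x)_\nu\in\p L'^\nu\subset L'^!_\nu$ by (GKM), and we can choose $x'$ with $x'_\mu=0$.
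\end{proof}

\subsection{Bimodules and test objects}
We consider $Z$-bimodules $B$ for which $L=R\otimes_ZB$ is a lattice and the right action of $z\in Z$ on $E_\la$ is multiplication by $\tau_\la(z)$. The group $W$ acts semilinearly on $L$, with $wE_\la=E_{w\la}$ and $L^W=B$. By flatness,
\begin{equation}\label{E:homs}
\Hom(L,L')=R\otimes_Z\Hom_{Z\text{-}Z}(B,B').
\end{equation}
We apply the terminology for $L$ to $B$.

\begin{definition}
A \emph{test object} for a dominant weight $\la$ is a bistandard bimodule, with lattice $N$, such that:
\begin{enumerate}
\item[(a)] $N^\la\neq0$, and $N^\mu=0$ for $\mu\succ\la$;
\item[(b)] the stalks of $N$ and $N^*$ are projective;
\item[(c)] each $r\in R^{W_\la}$ is the $\la$-component of a bimodule endomorphism.
\end{enumerate}
\end{definition}

\begin{prop}\label{P:test}
Let $B,B'$ be bistandard bimodules, with lattices $L,L'$.
\begin{enumerate}
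\item Let $N$ be a test object for $\la$. Every $u\in\Hom_R(L^\la,L'_{[\la]})$ is the $\la$-component of a sum of morphisms $L\to N\to L'$. If $u$ is $W_\la$-invariant, we can take bimodule maps.
\item Given a test object for each dominant weight in its support, $B$ is a direct summand of a finite sum of these objects.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Since $N^\la=N_{[\la]}$ is projective and nonzero, $u$ is a sum of composites $L^\la\to N^\la\to L'_{[\la]}$. The second map of each composite extends to $N\to L'$ by Lemma~\ref{L:lift}. The transpose of the first is a map
\[
e_\la(N^*)^\la=(N^\la)^*\longrightarrow(L^\la)^*=e_\la(L^*)_{[\la]}.
\]
It extends to $N^*\to L^*$ by the same lemma. This proves the first assertion.

By \eqref{E:homs} we can write $u=\sum_jr_j(h_jg_j)_\la$, with bimodule maps $g_j,h_j$ and $r_j\in R$. If $u$ is invariant, apply the Demazure operator of the longest element of $W_\la$. This operator fixes invariants and projects $R$ onto $R^{W_\la}$, so we may assume $r_j\in R^{W_\la}$. Now use (c).

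(2) Let $\varphi$ be a nonzero endomorphism of $B$, and let $\la$ be the largest weight with $\varphi_\la\ne0$. Then $\la$ is dominant, and $\varphi_\la$ is an invariant element of $\Hom(L^\la,L_{[\la]})$. Subtract the sum given by (1), and repeat. This shows that the identity of $B$ is a sum of maps that factor through test objects.
\end{proof}

\section{$K$-theory of the affine Grassmannian}\label{S:geom}

\subsection{The affine Grassmannian}
Let $\TT$ be the maximal torus of $\hat G=G\times\C^*$, with representation ring $R$. Let $\GG$ be the affine Kac--Moody group with maximal torus $\TT$ and real roots $q_\al^{2m}e^\al$, for $\al$ a root and $m\in\Z$. We extend $\GG$ by diagram automorphisms so that its Weyl group is $W\ltimes\{\tau_\la\mid\la\in P\}$. Let $\PP$ be the parahoric subgroup with Levi factor $\hat G$, and put $\Gr=\GG/\PP$.

If $G$ is simply-laced, $\Gr$ is the usual affine Grassmannian of the Langlands dual group. For $G$ of type $B_n,C_n,F_4,G_2$, it is the twisted affine Grassmannian of type $D_{n+1}^{(2)},A_{2n-1}^{(2)},E_6^{(2)},D_4^{(3)}$.

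The $\TT$-fixed points are the cosets $\tau_\la\PP$, which we denote by $\la$. The $\TT$-stable curves are the edges of Section~\ref{S:lat}, and their $K$-theoretic Euler classes are the labels. Let $I\subset\PP$ be the Iwahori subgroup of the alcove that contains small positive multiples of $-\ve$. The orbit $C_\la=I\la$ is an affine space whose Euler class at $\la$ is $e_\la$, up to a unit. The union $\bigcup_{\mu\preceq\la}C_\mu$ is closed.

\subsection{The convolution category}
An object of $\Conv$ is a smooth projective $\PP$-variety $Y$, with finitely many $\TT$-fixed points, together with an equivariant map $f:Y\to\Gr$. Morphisms are the groups $K^{\hat G}(Y\times_\Gr Y')$ of equivariant coherent sheaves, composed by convolution \cite[5.2]{CG}. The monoidal structure is $Y*Y'=(Y\times_\Gr\GG)\times^\PP Y'$ on objects, and the twisted exterior product on morphisms.

Put $\Gamma(Y)=K^{\hat G}(Y)$. This is a $Z$-bimodule, where a representation $V$ of $\hat G$ acts on the right through the vector bundle $f^*(\GG\times^\PP V)$. Morphisms act by convolution. For dominant $\la$, choose a Bott--Samelson resolution $X_\la$ of $\overline{C_\la}$ and put $Y_\la=\PP\times^IX_\la$.

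\begin{thm}\label{T:geom}
The functor $\Gamma$ is monoidal and fully faithful. Each $\Gamma(Y)$ is bistandard, and $\Gamma(Y_\la)$ is a test object for $\la$.
\end{thm}
\begin{proof}
Since $G$ is simply-connected, $R\otimes_ZK^{\hat G}=K^{\TT}$ \cite[6.1]{CG}. Let $L=K^\TT(Y)$. By the localization theorem, $\F\otimes L$ has a basis indexed by the fixed points, and we grade it by their images in $\Gr$. The Bia\l{}ynicki-Birula decomposition shows that $L$ is free and that the pairing $\chi(Y,\cdot\otimes\cdot)$ is perfect. Thus $L\cong L^*$.

Let $\p$ have height one, and let $S\subset\TT$ be the common kernel of the characters that are congruent to $1$ modulo $\p$. Then $L_\p=K^\TT(Y^S)_\p$. The components of $\Gr^S$ are points and the curves of the $\p$-edges. Pulling back $K$-theory classes from these components proves (GKM).

Choose a generic cocharacter whose attracting cells in $\Gr$ are the orbits of an Iwahori subgroup that fixes $\la$. Only $\la$ is attracted to $\la$. So the fibre $Y|_\la=f^{-1}(\la)$ and its complement are unions of Bia\l{}ynicki-Birula cells of $Y$. It follows that $L^!_\la=K^\TT(Y|_\la)$, and that this is a free direct summand of $L$. By duality, the stalks of $L$ are free. Moreover $f^{-1}(C_\la)\cong C_\la\times Y|_\la$. Hence $L_{\preceq\la}$ is the $K$-group of $f^{-1}(\bigcup_{\mu\preceq\la}C_\mu)$, and the self-intersection formula gives $L_{[\la]}=e_\la^{-1}L^!_\la$. So $L$ is bistandard.

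In the same way, $Y\times_\Gr Y'$ is stratified by the paved varieties $C_\la\times Y|_\la\times Y'|_\la$. The corresponding subquotient of its $K$-group maps isomorphically onto
\[
e_\la^{-1}\,(L^*)^!_\la\otimes_RL'^!_\la=\Hom_R(L^\la,L'_{[\la]}).
\]
The right side contains the $\la$-component of every morphism that vanishes in degrees $\succ\la$. By induction on $\la$, we get $K^\TT(Y\times_\Gr Y')\cong\Hom(L,L')$. Full faithfulness follows from \eqref{E:homs}.

The twisted exterior product $\Gamma(Y)\otimes_Z\Gamma(Y')\to\Gamma(Y*Y')$ commutes with convolution. After tensoring with $R$ it becomes an isometry between free modules of equal rank with perfect pairings. So it is an isomorphism.

For $Y_\la$, conditions (a) and (b) now hold. An element of $R^{W_\la}=K^{\hat G}(\PP\la)$ pulls back to the open set $f^{-1}(\PP\la)$ and extends to a class on $Y_\la$. Multiplication by this class proves (c).
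\end{proof}

\section{The Whittaker functor}\label{S:W}

\subsection{Integral forms}
We follow the conventions of \cite{Lu}:
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.
\]
Here $K_\gamma$ acts on the weight $\la$ by $q^{(\gamma,\la)}$, and $K_i=K_{\al_i}$. A \emph{$U_A$-module} is a $P$-graded module of type one that is free of finite rank over $A$. Its left and right duals are isomorphic, and we write $V^\vee$ for either.

Let $V(\la)$ be the Weyl module and $\nabla(\la)=V(-w_0\la)^\vee$. A module is \emph{good} if it is filtered by modules $\nabla(\la)$. It is \emph{tilting} if it is good and has a Weyl filtration. We use the following standard facts; see \cite[Chs.~27, 29]{Lu} and \cite[\S4]{Ro}.
\begin{itemize}
\item Weyl filtrations are preserved by tensor products and by restriction to Levi subalgebras.
\item If $V$ has a Weyl filtration and $V'$ is good, then $\Ext^1(V,V')=0$, and $\Hom(V,V')$ commutes with base change.
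\item For each dominant $\la$ there is a tilting module $T(\la)$ of highest weight $\la$ with $\rk T(\la)_\la=1$. It contains $V(\la)$, and the quotient has a Weyl filtration.
\end{itemize}

Write the quasi-$R$-matrix as $\Theta=\sum y_u\otimes u$, where $u$ runs over a homogeneous basis of $U_A^+$. The $y_u$ lie in $U_A^-$ \cite[24.1.6]{Lu}, and they span the dual of $U_A^+$ for the Drinfeld pairing. Let $\NN$ be the $A$-span of the elements $y_uK_{\deg u}$. It is an algebra, and its part of degree $-n\al_i$ is spanned by $f_i^n$, where $f_i=(q_{\al_i}-q_{\al_i}^{-1})F_iK_i$. The commutation formula in the Drinfeld double shows that
\[
\UU=\NN\otimes A[K_{2\gamma}\mid\gamma\in P]\otimes U_A^+
\]
is an algebra with $\Delta\UU\subset U_A\otimes\UU$. It is the even part of the mixed quantum group of \cite{Ga}.

\subsection{The category $\HH$}
For a $U_A$-module $N$, the inverse of the double braiding of $N$ with a variable module is
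\[
\LL_N=q^{(\cdot,\cdot)}\,\Theta_{21}^{-1}\,q^{(\cdot,\cdot)}\,\Theta^{-1}\in\End_A(N)\otimes\UU .
\]
The matrix entries of all the $\LL_N$ span the reflection equation algebra $O_A\subset\UU$. Let $\HH(V,V')$ be the set of elements of $\Hom_A(V,V')\otimes O_A$ that commute with the diagonal action of the quantum group. These are the maps of equivariant $O_A$-modules $V\otimes O_A\to V'\otimes O_A$. They act as natural transformations from $V\otimes-$ to $V'\otimes-$.

The category $\HH$ has the tilting modules as objects, and these morphisms. It is monoidal under composition of functors. We write composition from left to right, so that $V*V'=V'\otimes V$.

\subsection{Verma flags}
We work with $P$-graded $\UU\otimes_AR$-modules on whose part of degree $\nu$ the element $K_{2\gamma}$ acts by $q^{2(\nu-\rho,\gamma)}e^\gamma$. The Verma module $M_\la$ is free over $\NN\otimes R$ on a highest vector of degree $\la$. We write $M=M_0$, with highest vector $m$. If $X$ has a finite Verma flag, so does $V\otimes X$. Put $\Sing_\la X=\Hom(M_\la,X)$.

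Two families of natural endomorphisms act on these modules. Quantum traces of the $\LL_N$ give an embedding $Z\to\HH(A,A)$, and $z\in Z$ acts on $M_\la$ by $\tau_\la(z)$. The quantum Casimir operator \cite[6.1]{Lu} is built from $\Theta$, so it is defined over $A$. Suitably normalized, it acts on $M_\la$ by $c_\la=q^{(\la,\la)}e^\la$. In particular, over $\F$ a module with a Verma flag is a direct sum of Verma modules.

\begin{lem}\label{L:blocks}
Let $\p$ have height one, let $\pi$ be a uniformizer of $R_\p$, and let $X$ have a Verma flag. Then $X_\p$ is a direct sum of blocks of two kinds. Those of the first kind are $M_\la^{\oplus r}$, with $\la$ on no $\p$-edge. Those of the second kind are
\begin{equation}\label{E:block}
\{(x,y)\in\pi^{-1}M_\la^{\oplus r}\oplus M_\mu^{\oplus s}\mid \pi x\equiv\theta(y)\bmod\pi\}.
\end{equation}
Here $\{\la,\mu\}$ is a $\p$-edge with $\la$ the higher weight, and $\theta:\bar M_\mu^{\oplus s}\to\bar M_\la^{\oplus r}$ is a homomorphism of the reductions modulo $\pi$.
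\end{lem}
\begin{proof}
Decompose $X_\p$ by classes in $P/Q$, and by the eigenvalues modulo $\p$ of $Z$ and of the Casimir operator. Suppose that $\la\ne\mu$ occur in the same summand. From $c_\la\equiv c_\mu$ we see that $e^{\la-\mu}$ is congruent to a power of $v$, so $\p\cap A=0$. Next, $\tau_\la\equiv\tau_\mu w$ on $R$ for some $w\in W$. We have $w\neq1$ because $v$ has infinite order modulo $\p$, and then $w$ is a reflection $s_\al$ because $\p$ has height one. Thus
\[
e^{\langle\gamma,\al^\vee\rangle\al}\equiv q^{2(s_\al\mu-\la,\gamma)}\qquad\text{for all }\gamma\in P.
\]
Together with $\la-\mu\in Q$, this gives $\la-\mu=n\al$ for an integer $n$, and $a_{\la\mu}\in\p$.

So a summand that involves two weights is an extension of $M_\mu^{\oplus s}$ by $M_\la^{\oplus r}$, and it splits over $\F$. Since $c_\la/c_\mu=(1-a_{\la\mu})^n$, the difference $c_\la-c_\mu$ has valuation one. Hence the projection of the summand to its $\la$-part lies in $\pi^{-1}M_\la^{\oplus r}$. This gives \eqref{E:block}.
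\end{proof}

\subsection{Whittaker coinvariants}
Pair the elements $y_u$ with the monomials $E_1^{(a_1)}E_2^{(a_2)}\cdots$. The coproduct formula for divided powers shows that the resulting $A$-valued functional is multiplicative, up to a bicharacter of $Q$. The symmetric part of this bicharacter is removed by rescaling, and the skew part is removed by Sevostyanov's twist \cite{Se}. The result is as follows. There is a skew-adjoint operator $\beta$ on $P\otimes\Q$, with $2(\beta\al_i,\al_j)=\pm(\al_i,\al_j)$ for $i\ne j$, such that the algebra
\[
\NN^\flat=\bigoplus_\nu\NN_\nu K_{\beta\nu}
\]
has a character $\psi:\NN^\flat\to A$ with $\psi(f_iK_{-\beta\al_i})=1$. Note that $\nu/2\pm\beta\nu\in P$ for $\nu\in Q$.

Put $\eta=(1+\beta)/2$. Choose a lattice $\tilde P$ that contains $P/2$ and $\beta P/2$, and put $\tilde R=A[\tilde P]$. The elements $K_{2\gamma}$ with $\gamma\in\tilde P$ act on $\tilde X=\tilde R\otimes_RX$ by the same formula as before. Let $\kappa(\tilde X)$ be the module of $\psi$-coinvariants of $\NN^\flat$, and write $[x]$ for the class of $x$.

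For $x$ of degree $\nu$, give $e^\gamma x$ the degree $\gamma+\eta\nu$ in $\tilde P/P$. The action of $\NN^\flat$ preserves this degree. Let $L(X)$ be the part of $\kappa(\tilde X)$ of degree zero, so that $\kappa(\tilde X)=\tilde R\otimes_RL(X)$.

The functor $L$ is right exact. It is exact on modules with a Verma flag, since these are free over $\NN\otimes R$, and $L(M_\la)$ is free of rank one. The decomposition into Verma modules over $\F$ grades $\F\otimes L(X)$. The centre $Z$ acts on $L(X)$ on the right, by $\tau_\la$ in degree $\la$. We abbreviate $L(V\otimes M)$ to $L(V)$, and identify it with $V\otimes_AR$ by
\begin{equation}\label{E:triv}
x\longmapsto e^{-\eta\la}[x\otimes m]\qquad(x\in V_\la).
\end{equation}

Each $b\in L(V)$ equals $[\hat b\,m]$ for a unique $\hat b\in V\otimes A[K_{2\gamma}\mid\gamma\in\tilde P]$. For any Verma module $X$, with highest vector $m_X$, define
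\[
b_X:\kappa(X)\to\kappa(V\otimes X),\qquad[m_X]\mapsto[\hat b\,m_X].
\]

\subsection{The Weyl group action}
Call an $A$-algebra map $t:\tilde R\to\C(v)$ \emph{integral} if $t(e^{\al_i})=q_{\al_i}^{2n_i}$ with $n_i\in\Z$ for all $i$. The specialization $M(t)$ of $M$ is then the ordinary Verma module of highest weight $\sum n_i\omega_i-\rho$, twisted by a one-dimensional module. The group $W$ acts on integral points by $s_it=t\circ\tau_{-n_i\al_i}$, which agrees with $t\circ s_i$ on $R$.

The restrictions of integral points to $R$ are the points $zq^{2\mu}$, with $z$ central in $G$ and $\mu\in P$. They are Zariski dense in $\operatorname{Spec}R$. They are also dense in every component of the zero set of a label, because the kernel of a root is the product of its identity component and the centre.

We recall the following from \cite[4.4]{Jo}. Nonzero maps between the $M(t)$ are injective, are unique up to scalars, and occur only within $W$-orbits. There is a nonzero map $M(s_\al t)\to M(t)$ if $\al>0$ and $t(e^\al)=q_\al^{2n}$ with $n>0$.

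\begin{prop}\label{P:Waction}
The map $\kappa(\theta)$ is nonzero for every nonzero $\theta:M(t')\to M(t)$. For each $U_A$-module $V$ there is a semilinear action of $W$ on $L(V)$, commuting with the right action of $Z$ and with all $\Phi\in\HH(V,V')$, such that:
\begin{enumerate}
\item $L(V)=R\otimes_ZB(V)$, where $B(V)=L(V)^W$;
\item $b\in L(V)$ lies in $B(V)$ if and only if the maps $b_{M(t)}$ commute with all homomorphisms between the $M(t)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\al=\al_i$, $f=f_i$, $K=K_i$, and suppose $n=n_i\ge0$. Let $\theta:M(s_it)\to M(t)$ send the highest vector to $f^nm$. The element $K_{\beta\al}$ commutes with $f$, and acts on $m$ by $c=q^{-(\rho,\beta\al)}t(e^{\beta\al/2})$. We have $[fy]=[K_{\beta\al}y]$ for all $y$, so $\kappa(\theta)$ is multiplication by $c^n$.

From $\Delta f=f\otimes1+K\otimes f$ and the identity $1\otimes u=\sum\Delta(u_{(2)})(S^{-1}u_{(1)}\otimes1)$ we get
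\[
x\otimes f^nm=\sum_j\binom nj_{q_\al^{-2}}f^{n-j}\bigl(K^{j-n}x_j\otimes m\bigr),\qquad x_j=\bigl(-(q_\al-q_\al^{-1})F_i\bigr)^jx,
\]
with Gaussian binomial coefficients. For $x\in V_\la$, this gives
\[
c^{-n}[x\otimes f^nm]=\sum_j\binom nj_{q_\al^{-2}}c^{-j}\,q^{-2(n-j)(\al,\eta\la)}\,q_\al^{2j(n-j)}\,[x_j\otimes m].
\]
Use the bases \eqref{E:triv} at $s_it$ and at $t$. The factor $q^{-2n(\al,\eta\la)}$ then cancels, and $q_\al^{2n}=t(e^\al)$. So $\kappa(1\otimes\theta)/\kappa(\theta)$ is the value at $t$ of an operator of the form
\[
r_i(x)=x+\sum_{j\ge1}\pm v^{*}\,e^{j(\al/2-\beta\al)}\prod_{l=0}^{j-1}\bigl(1-q_\al^{2l}e^{-\al}\bigr)\;F_i^{(j)}x ,
\]
where the exponents $*$ do not depend on $t$. This operator is unitriangular with entries in $R$, and $r_i\equiv1\bmod(1-e^\al)$.

Let $s_i$ act on $L(V)=V\otimes R$ by $r_i\circ(1\otimes s_i)$. By density, $s_i$ commutes with the right action of $Z$ and with every $\Phi$. The braid relations hold at dominant integral points, by uniqueness of Verma embeddings, and hence everywhere.

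The operator $s_i^2$ is $R$-linear and commutes with $Z$, so it preserves the grading. Therefore it preserves the Verma flag, that is, it maps $V_\la\otimes R$ into the sum of the weight spaces $\geq\la$. It also differs from the identity by an operator that lowers weights. Hence $s_i^2=1$.

Since $s_i\equiv1\bmod(1-e^{\al_i})$, the Demazure operators preserve $L(V)$. Together with $R$ they generate $\End_Z(R)$ \cite{HLS}, so Morita theory gives (1).

By construction, $b$ is invariant if and only if it commutes with the simple embeddings considered above. These induce isomorphisms on $\kappa$ and on $\kappa(V\otimes-)$. Any $M(t)$ embeds in the dominant Verma module of its orbit by a composite of simple embeddings. By uniqueness, the first assertion and (2) follow for an arbitrary $\theta$.
\end{proof}

\begin{prop}\label{P:Lff}
On modules with a Verma flag, $L$ is a fully faithful functor to lattices.
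\end{prop}
\begin{proof}
Both spaces of morphisms are intersections of their localizations, so we may work at a prime $\p$ of height one. The functor $L$ sends the block \eqref{E:block} to the module defined by the same formula, with $L(\theta)$ in place of $\theta$. This proves (GKM).

A morphism between two such blocks is a pair of matrices $(u,w)$ over $R_\p$ with $u\theta=\theta'w$. A morphism between their lattices is a pair with $uL(\theta)=L(\theta')w$. So it suffices to show that $L$ is injective on $\Hom(\bar M_\mu,\bar M_\la)$. Clear denominators in a nonzero homomorphism, and specialize it to an integral point where it remains nonzero. Proposition~\ref{P:Waction} now applies.
\end{proof}

\begin{prop}\label{P:mon}
The functor $V\mapsto B(V)$, from $\HH$ to $Z$-bimodules, is monoidal.
\end{prop}
\begin{proof}
Let $X$ have a Verma flag. Over $\F$ it is a sum of Verma modules, so the maps $b_X$ define a natural map
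\begin{equation}\label{E:mon}
L(X)\otimes_ZB(V)\longrightarrow\F\otimes L(V\otimes X).
\end{equation}
We claim that it is an isomorphism onto $L(V\otimes X)$. For $X=M_\la$ this follows from \eqref{E:triv} and Proposition~\ref{P:Waction}(1). In general it suffices to check it in height one, for a block \eqref{E:block}. The two lattices are then defined by $L(\theta)\otimes1$ and by $L(1\otimes\theta)$. These maps agree at integral points by Proposition~\ref{P:Waction}(2), so they agree by density.

Take $X=V'\otimes M$. For a dense set of integral $t$, the module $V'\otimes M(t)$ is a sum of Verma modules with distinct central characters. There $b\in B(V)$ commutes with the maps $1_{V'}\otimes\theta$. By Proposition~\ref{P:Waction}(2), the map \eqref{E:mon} therefore sends $B(V')\otimes_ZB(V)$ into $B(V\otimes V')$. This restriction is an isomorphism by faithful flatness. It is given by composition of natural maps, so it is associative and compatible with morphisms in $\HH$.
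\end{proof}

\section{Morphisms}\label{S:ff}
The determinant in the next proof is that of Parthasarathy, Ranga Rao and Varadarajan, computed for quantum groups in \cite{JL}. We need it exactly, up to a unit of $R$.

\begin{thm}\label{T:ff}
The functor $B$ is fully faithful on $\HH$.
\end{thm}
\begin{proof}
The annihilator of $M$ in $\UU$ is zero, so $B$ is faithful by Proposition~\ref{P:Lff}. By that proposition, \eqref{E:homs} and duality, it remains to show that $\HH(A,V)$ spans $\Sing_0(V\otimes M)$ over $R$ whenever $V$ is good.

The module $\Sing_0(V\otimes M)$ has rank $d=\rk V_0$. Let $\epsilon:\Sing_0(V\otimes M)\to V_0\otimes R$ take the coefficient of $m$. Put
\[
n_\al=\sum_{j>0}\rk V_{j\al},\qquad\sigma=\sum_in_{\al_i}\omega_i=\tfrac12\sum_{\al>0}n_\al\al,\qquad D=\prod_{\al>0}\prod_{j>0}(1-q_\al^{-2j}e^\al)^{\rk V_{j\al}}.
\]

We first show that $\det\epsilon$ is divisible by $D$ at every prime $\p$ of height one. Let $\p$ contain $1-q_\al^{-2j}e^\al$, which is the label of the edge $\{0,-j\al\}$. The weight $0$ is the highest in its block. So on subquotients of modules with a Verma flag over $R_\p$, the functor $\Sing_0$ takes the part of degree zero of that block. It is thus exact, and it commutes with reduction modulo $\p$. By density there is an embedding $\bar M_{-j\al}\to\bar M$. Its image does not meet degree zero. Hence $\epsilon\bmod\p$ kills the subspace $\Sing_0(V\otimes\bar M_{-j\al})$, which has dimension $\rk V_{j\al}$. This proves the divisibility.

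Next we construct elements of $\HH(A,V)$. For dominant $\mu$, evaluation at the tensor product of the lowest and highest vectors gives \cite[23.3.8]{Lu}
\[
\Hom\bigl(V(-w_0\mu)\otimes V(\mu),V\bigr)=\{x\in V_0\mid E_i^{(j)}x=0\text{ for all $i$ and }j>\langle\mu,\al_i^\vee\rangle\}.
\]
The left side is exact on good modules. Each dual canonical basis vector $x\in\nabla(\la)_0$ lies in the right side for $\mu=\sum_i\varepsilon_i(x)\omega_i$, where the $\varepsilon_i$ are the crystal functions \cite{Ka2}. Lift these vectors through a good filtration of $V$. We obtain a basis $x_1,\dots,x_d$ of $V_0$ and dominant weights $\mu_1,\dots,\mu_d$, such that $x_l$ lies in the right side for $\mu_l$. Counting $\al_i$-strings gives $\sum_l\mu_l=\sigma$.

Let $N=T(\mu_l)$. The map attached to $x_l$ extends to $g:N^\vee\otimes N\to V$, because the quotient by $V(-w_0\mu_l)\otimes V(\mu_l)$ has a Weyl filtration. Put
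\[
\Phi_l=(g\otimes1)(1\otimes\LL_N)(\mathrm{coev}\otimes1)\in\HH(A,V).
\]
If $n$ has weight $\nu$, then $\LL_N(n\otimes m)$ equals $n\otimes K_{2\nu}m$ plus terms of lower degree in $M$. So $\epsilon(\Phi_l)$ involves only monomials $e^\nu$ with $\nu$ a weight of $N$. Its coefficient of $e^{\mu_l}$ is $x_l$, up to a unit.

It follows that $D'=\det(\epsilon(\Phi_1),\dots,\epsilon(\Phi_d))$ is supported in the convex hull of $W\sigma$, and that its coefficient of $e^\sigma$ is a unit. The Newton polytope of $D$ is the zonotope $\sum_{\al>0}n_\al[0,\al]$, which is a translate of that convex hull. Since $D$ divides $D'$, the quotient $D'/D$ is a unit. Therefore the $\Phi_l$ span $\Sing_0(V\otimes M)$ at every prime of height one. As they generate a free submodule, they form a basis.
\end{proof}

\section{Tilting modules give bistandard bimodules}\label{S:std}

\subsection{A vanishing theorem}
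The next proof uses the highest weight structure on modules for a Borel subalgebra, due to van der Kallen \cite{vdK} and, for quantum groups, to Woodcock \cite{Wo}. We include its derivation from canonical bases.

\begin{prop}\label{P:van}
If $V$ is good and $\la$ is dominant, then $\Sing_\la(V\otimes M)$ is a projective $R$-module.
\end{prop}
\begin{proof}
Let $\Lambda=\bigoplus_{\mu\in P}U_A^+1_\mu$, whose modules are the $P$-graded $U_A^+$-modules. Let $\one_\la$ be the module of rank one in degree $\la$. The reduced bar complex for $\Ext_\Lambda^\bullet(\one_\la,V\otimes M)$ is a bounded complex of free $R$-modules of finite rank, and its $H^0$ is $\Sing_\la(V\otimes M)$. It suffices to show that its higher cohomology vanishes. By considering the top nonzero cohomology group, we see that it is enough to do this after base change to each residue field of $A$. We now work over such a field.

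Let $\mu^+$ be the dominant weight in $W\mu$. Let $D(\mu)\subset V(\mu^+)$ be the Demazure module generated by the extremal vector of weight $\mu$. It is spanned by canonical basis vectors \cite{Ka}. We claim that
\begin{equation}\label{E:dem}
D(\mu)\otimes\one_\nu\ \text{ and }\ V(\nu)\otimes D(\mu)\ \text{ are filtered by Demazure modules, for dominant }\nu.
\end{equation}
Indeed, $\Theta$ acts through $U^+$ on the second tensor factor. So these modules are spanned by canonical basis vectors of $V(\mu^+)\otimes V(\nu)$ and $V(\nu)\otimes V(\mu^+)$, respectively \cite[27.3]{Lu}. A based module has a filtration by based submodules whose subquotients are Weyl modules with their canonical bases, with larger highest weights lying deeper \cite[27.1.7--8]{Lu}. The two subsets of the crystal that occur here meet each connected component in a Demazure crystal or not at all \cite{LLM,Ko}. This proves \eqref{E:dem}.

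The projective module $\Lambda1_\mu$ is the limit of the modules $D(-n\rho)\otimes\one_{\mu+n\rho}$. The ambient tensor product is generated by a single vector of weight $\mu$. So all its constituents have $\mu$ as a weight, and $V(\mu^+)$ occurs at most once. By \eqref{E:dem}, the module $\Lambda1_\mu$ therefore has a descending filtration, finite in each degree, with top quotient $D(\mu)$ and with further subquotients $D(\mu')$ for $|\mu'|>|\mu|$.

Order $P$ by length, and order each orbit so that $\mu$ is the largest weight of $D(\mu)$. We have shown that $\Lambda$-modules form a highest weight category with standard objects $D(\mu)$. By the general theory \cite{CPS}, there are costandard modules $C(\mu)$ with $\Ext^{>0}(D(\mu'),C(\mu))=0$. Moreover, the graded dual $\Lambda^*$ has an increasing bimodule filtration with subquotients $D(\mu)^*\otimes C(\mu)$.

Let $N$ be a finite-dimensional $\Lambda$-module. The formula for $\LL_N(n\otimes m)$ uses only the action of $U^+$ on $N$, and defines a $\Lambda$-linear map $N\to N\otimes M$. The adjoint maps $N^\vee\otimes N\to M$ are compatible as $N$ varies. They define a $\Lambda$-linear map $\Lambda^*\to M$, for the coadjoint action on $\Lambda^*$. By the duality between $\NN$ and $U^+$, it sends $(U^+_\nu1_\mu)^*$ isomorphically onto $e^\mu\NN_{-\nu}m$. So it is an isomorphism, and $M$ is filtered by the modules $D(\mu)^\vee\otimes C(\mu)$.

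Finally, by duality and the braiding with $V^\vee$,
\[
\Ext^i\bigl(\one_\la,V\otimes D(\mu)^\vee\otimes C(\mu)\bigr)=\Ext^i\bigl(V^\vee\otimes D(\mu)\otimes\one_\la,\;C(\mu)\bigr).
\]
Since $V^\vee$ has a Weyl filtration, two applications of \eqref{E:dem} show that this vanishes for $i>0$.
\end{proof}

\subsection{Rank one}
Fix a simple root $\al=\al_i$. Define $M^i$ and $L^i$ in the same way as $M$ and $L$, using only the generators indexed by $i$.

Let $V$ be a $U_A$-module. For a coset $c\in P/\Z\al$, let $V[c]$ be the sum of the weight spaces in $c$. Order the cosets compatibly with dominance, and filter $V\otimes M$ accordingly. The subquotient for $c$ is free over $\NN\otimes R$ on $V[c]\otimes m$, and its part with degrees in $c$ is $V[c]\otimes M^i$. Hence $L(V)$ has a filtration with subquotients $L^i(V[c])$. In particular, $L^i(V')$ is a lattice for every $A$-free subquotient $V'$ of $V[c]$ over the Levi subalgebra.

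Say that a lattice is \emph{$\al$-standard} if it is standard when $e_\la$ is formed using only the edges parallel to $\al$.

\begin{lem}\label{L:rankone}
If $V'$ is a dual Weyl module for the Levi subalgebra, then $L^i(V')$ is $\al$-standard. If $V'$ is a Weyl module, then $L^i(V')^*$ is $\al$-standard. This holds for either sign of $(\al,\ve)$.
\end{lem}
\begin{proof}
Let $\la_j=\la_0-j\al$, for $0\le j\le n$, be the weights of $V'$. Let $\Psi$ be the ring of $R$-valued functions on these weights whose values at $\la_j$ and $\la_l$ are congruent modulo $a_{\la_j\la_l}$. Up to extension of scalars, it is the equivariant $K$-cohomology of a Schubert variety in the affine Grassmannian of $SL_2$. It has a basis of Schubert classes $\psi^\la$, where $\psi^\la$ vanishes below $\la$ and $\psi^\la(\la)$ is the product of the labels of the edges going down from $\la$ \cite[Lemmas 2.3, 2.5 and Theorem 3.1]{LSS}. The dual basis shows that $\Psi^*$ is $\al$-standard. We identify both lattices in the statement with $\Psi^*$.

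A dual Weyl module has a basis $x_j$ of weight $\la_j$ with $E_ix_j=[j]x_{j-1}$. In $M^i$, the vector $E_if_i^lm$ is a unit times $[l](q_\al^{-2l}e^\al-1)f_i^{l-1}m$. Solving the resulting recurrence, we find singular vectors
\[
\sigma_j=\sum_{l=0}^j(\text{unit})\begin{bmatrix}j\\l\end{bmatrix}\prod_{h=l+1}^j(q_\al^{-2h}e^\al-1)\;x_{j-l}\otimes f_i^lm .
\]
Over any residue field of $R$ in which $v$ is transcendental, $\sigma_j$ spans the singular vectors of its degree.

Evaluation at the classes $[\sigma_j]$ embeds $L^i(V')^*$ in $R^{n+1}$. Let $g$ be the functional that takes the coefficient of $[x_0\otimes m]$. Only the term $l=j$ contributes to $g[\sigma_j]$, so these values are units. By (GKM) and reflexivity, $\Psi g\subset L^i(V')^*$.

Suppose that $\p$ has height one and contains $a_{\la_j\la_l}$, with $j<l$. Then $f_i^{l-j}\sigma_j$ is singular modulo $\p$, and hence proportional to $\sigma_l$. So $[\sigma_j]$ and $[\sigma_l]$ are proportional modulo $\p$. In these two coordinates, $L^i(V')^*_\p$ is therefore a proper submodule of $R_\p^2$, while $(\Psi g)_\p$ has colength one. It follows that $L^i(V')^*=\Psi g$.

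Now let $V'$ be a Weyl module, with lowest vector $x$. By duality, the vector $\sigma_{n-j}$ for $V'^\vee\otimes M^i_{\la_j}$ gives a map $V'\otimes M^i\to M^i_{\la_j}$. This map sends $x\otimes m$ to a unit times $f_i^{n-j}$ applied to the highest vector. These maps embed $L^i(V')$ in $R^{n+1}$, and they send $[x\otimes m]$ to a vector of units. Modulo a prime $\p$ as above, such maps are unique up to scalars. Composing the $l$th map with $\bar M^i_{\la_l}\to\bar M^i_{\la_j}$ shows that the two coordinates are again proportional. Hence $L^i(V')=\Psi\cdot[x\otimes m]$.
\end{proof}

\subsection{The general case}
\begin{thm}\label{T:std}
If $V$ is tilting, then $B(V)$ is bistandard.
\end{thm}
\begin{proof}
We apply Lemma~\ref{L:crit}(1) to $L=L(V)$ and to $L^*$. By Proposition~\ref{P:Lff}, we have $L^!_\la=\Sing_\la(V\otimes M)$. This is projective for dominant $\la$ by Proposition~\ref{P:van}, and for all $\la$ by the action of $W$. Likewise,
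\[
(L^*)^!_\la=\Hom(V\otimes M,M_\la)=\Hom(M,V^\vee\otimes M_\la)
\]
is the twist of $\Sing_{-\la}(V^\vee\otimes M)$ by $\tau_\la$. So it is projective too. Now let $\p$ have height at most two.

Suppose first that all $\p$-edges are parallel to one root $\al$. This case includes all primes of height one. Using the action of $W$, at the cost of changing $\ve$, we may assume that $\al=\al_i$. By (GKM), $L_\p$ is the direct sum of the lattices $L^i(V[c])_\p$. Each $V[c]$ has both a good filtration and a Weyl filtration over the Levi subalgebra. The resulting extensions of lattices split at every prime of height one. If the prime meets $A$ trivially, this follows from complete reducibility over $\Q(v)$. Otherwise it follows from (GKM), as there are no edges. Lemmas~\ref{L:rankone} and~\ref{L:crit}(3) now show that $L_\p$ and $L_\p^*$ are standard.

In the remaining case, $\p$ contains the labels of two edges that are not parallel. The quotient of $R$ by these two labels is a free $A$-module of codimension two, so $\p\cap A=0$. Hence there is a linear form $h$ on $P\otimes\mathbb R$ such that $e^\al\equiv q^{h(\al)}\bmod\p$ whenever $\al$ is the root of a $\p$-edge. For such an edge, $h(\al)=-(\la+\mu,\al)$. Choose the positive system on which $h-\delta(\cdot,\ve)$ is positive, for a small $\delta>0$. By \eqref{E:orient}, the higher end of each $\p$-edge, for this positive system, is the smaller end for $\prec$.

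The Verma flag of $V\otimes M$ shows that the modules $L_{[\la]}$ are free for a total order in which higher weights come first. By the action of $W$, this is true for every positive system. So $(L_\p)_{[\la]}$ is also free for $\prec$, by Lemma~\ref{L:crit}(2). The equality $e_\la L_{[\la]}=L^!_\la$ holds in height one by the first case, and therefore holds at $\p$. For $L^*$, use the dual flag and the opposite positive system.
\end{proof}

\section{The equivalence and tilting characters}\label{S:main}

\subsection{The equivalence}
\begin{thm}\label{T:main}
The monoidal functors $\Gamma$ and $B$ identify the additive Karoubi envelopes of $\Conv$ and $\HH$ with the category of bistandard $Z$-bimodules. If $\la_1,\dots,\la_n$ are minuscule, then $\PP\la_1*\dots*\PP\la_n$ corresponds to $V(\la_1)*\dots*V(\la_n)$.
\end{thm}
\begin{proof}
Both functors are monoidal, are fully faithful, and take bistandard values. This is the content of Theorems~\ref{T:geom}, \ref{T:ff} and~\ref{T:std} and Proposition~\ref{P:mon}. By Proposition~\ref{P:test}(2), every bistandard bimodule is a summand of a sum of objects $\Gamma(Y_\la)$.

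In particular, this applies to $B(T(\la))$, which therefore satisfies condition (b) for a test object. It clearly satisfies (a). It satisfies (c) by Proposition~\ref{P:test}(1), applied with the test object $\Gamma(Y_\la)$. So $B(T(\la))$ is a test object, and every bistandard bimodule is also a summand of a sum of objects $B(T(\la))$.

Let $\la$ be minuscule. Then $V(\la)$ is tilting, and $\Gamma(\PP\la)=R^{W_\la}$ is a test object with endomorphism ring $R^{W_\la}$. By Proposition~\ref{P:test}(2), $B(V(\la))$ is a projective module of rank one over this ring. The ring is factorial, so $B(V(\la))\cong\Gamma(\PP\la)$. The last assertion follows because the functors are monoidal.
\end{proof}

The restriction to minuscule objects is the conjecture of \cite{CK}, with a root of $q$ adjoined to the scalars.

\subsection{The character formula}
Fix a homomorphism from $A$ to a field $k$. Let $\spe:R\to A$ be given by $e^\gamma\mapsto q^{2(\rho,\gamma)}$, and let $\m$ be the kernel of the composite $R\to k$. Let $\hat R$ be the completion of $R_\m$, and $\hat A$ the corresponding completion of $A$. We extend scalars to $\hat R$ in lattices and in their spaces of morphisms. The Krull--Schmidt theorem then applies.

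For dominant $\la$, let $\BB_\la$ be a summand of $\hat R\otimes_RK^\TT(Y_\la)$ with nonzero stalk at $\la$, cut out by a primitive idempotent of $\hat R\otimes_RK^\TT(Y_\la\times_\Gr Y_\la)$. Let $m_{\nu\la}$ be the rank of its stalk at $\nu$. For any $\nu\in P$, put
\[
\chi(\nu)=\frac{\sum_w(-1)^{\ell(w)}e^{w(\nu+\rho)}}{\sum_w(-1)^{\ell(w)}e^{w\rho}}.
\]

\begin{thm}\label{T:char}
The lattice $\BB_\la$ is unique up to isomorphism, and
\[
\ch T_k(\la)=\sum_{\nu\in P}m_{\nu\la}\,\chi(\nu).
\]
\end{thm}
\begin{proof}
Let $V=T(\la)$ and $\hat L=\hat R\otimes_RL(V)$. Since $B(V)$ is a test object, Proposition~\ref{P:test}(1) gives an endomorphism of $\BB_\la$ that factors through a sum of copies of $\hat L$ and is the identity in degree $\la$. It is invertible, because $\End(\BB_\la)$ is local. So $\BB_\la$ is isomorphic to a summand of $\hat L$. As $\hat L$ has rank one in degree $\la$, this determines $\BB_\la$. Let $\mathbf e$ be the corresponding idempotent of
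\[
\End(\hat L)=\hat R\otimes_Z\HH(V,V).
\]

The centre $Z$ acts on the trivial module through $\spe$. Evaluating natural transformations at the trivial module therefore gives a ring homomorphism
\[
\mathrm{ev}:\hat R\otimes_Z\HH(V,V)\longrightarrow\End_{U_{\hat A}}(\hat A\otimes V).
\]
It is surjective, because $\HH(V,V)$ contains $\End_{U_A}(V)$. Let $V'$ be the image of $\mathrm{ev}(\mathbf e)$. The ring $\End(V')$ is a quotient of $\End(\BB_\la)$. The latter is local and has the same residue field as $\hat R$, since it acts on a stalk of rank one. Endomorphisms of tilting modules commute with base change, so $k\otimes V'$ is zero or an indecomposable tilting module.

For $\Phi\in\HH(V,V)$, let $\tr_\nu\Phi\in R$ be the trace of $\Phi$ on the part of degree $\nu$ of $\F\otimes L(V)$. By Proposition~\ref{P:Waction}, we have $\tr_{w\nu}\Phi=w(\tr_\nu\Phi)$. Let $M[\mu]$ be the Verma module over $\Q(v)$ of highest weight $\mu-\rho$. The Verma flag shows that the weight-graded trace of $\Phi$ on $V\otimes M[w\rho]$ is
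\[
\sum_\nu\spe(\tr_\nu\Phi)\,\ch M[w(\rho+\nu)].
\]
The graded trace on $V\otimes X$ is additive in $X$, and the trivial module has class $\sum_w(-1)^{\ell(w)}M[w\rho]$ in the Grothendieck group. So the graded trace of $\mathrm{ev}(\Phi)$ is $\sum_\nu\spe(\tr_\nu\Phi)\chi(\nu)$. This identity extends $\hat R$-linearly. Applying it to $\mathbf e$ gives $\ch V'=\sum_\nu m_{\nu\la}\chi(\nu)$.

Every weight $\nu\ne\la$ of $V$ satisfies $|\nu+\rho|<|\la+\rho|$. Hence $e^\la$ has coefficient $m_{\la\la}=1$ in $\ch V'$. Thus $V'$ has highest weight $\la$, and $k\otimes V'=T_k(\la)$.
\end{proof}

\begin{cor}\label{C:zero}
Let $k=\C$, let $v$ map to any root of unity, and let $s\in\TT$ be the point given by $R\to\C$. Then $m_{\nu\la}$ is the total dimension of the stalk at $\nu$ of the intersection cohomology complex of the closure of $C_\la^s$ in $\Gr^s$.
\end{cor}
\begin{proof}
Extend scalars to the complete local ring of $\TT$ at $s$. The lattice $\BB_\la$ remains indecomposable, by the remark on residue fields in the last proof. Let $Y=Y_\la$. The localization and Riemann--Roch theorems identify the convolution algebra with the completed equivariant Borel--Moore homology of $Y^s\times_{\Gr^s}Y^s$. This is the completed equivariant $\Ext$ algebra of $f_*\C_{Y^s}$ \cite[5.11, 8.6]{CG}.

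The complex $f_*\C_{Y^s}$ is equivariant for the centralizer of $s$ in $I$, whose orbits are the affine spaces $C_\nu^s$. By the decomposition theorem, it is a sum of shifted intersection cohomology complexes of their closures. Projections onto these summands are primitive idempotents. The rank of such a summand at $\nu$ is the total dimension of its stalk, by localization. Since $\la$ is maximal in the support, only the complex of $\overline{C_\la^s}$ has a nonzero stalk at $\la$.
\end{proof}

When the zero weight lies in the interior of the fundamental alcove, these stalk dimensions are values at $1$ of affine Kazhdan--Lusztig polynomials. The signs in $\chi(\nu)$ then turn Theorem~\ref{T:char} into Soergel's formula \cite{So}.

\begin{ex}
Let $G=SL_2$, $\la=\al$, and $Y=\PP\omega*\PP\omega$. The lattice $K^\TT(Y)$ has ranks $1,2,1$ at $\al,0,-\al$. The edges $\{\al,-\al\}$, $\{\al,0\}$ and $\{0,-\al\}$ have labels whose images under $\spe$ are $1-q^2$, $1-q^4$ and $0$.

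If $q^4\ne1$ in $k$, then $\BB_\al$ is supported at $\al$, and the character is $\chi(\al)$. If $q^2=-1$ in characteristic zero, then $\BB_\al$ is the $K$-theory of the curve joining $\al$ and $0$, and the character is $\chi(\al)+\chi(0)$. If $q=1$ in characteristic two, the whole lattice is indecomposable. The character is then $\chi(\al)+2\chi(0)+\chi(-\al)=\chi(\al)+\chi(0)$.
\end{ex}

\begin{thebibliography}{JMW}
\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).
\bibitem[BFM]{BFM} R. Bezrukavnikov, M. Finkelberg and I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).
\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Hecke action on the principal block of a semisimple algebraic group}, Compos. Math. 158 (2022).
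\bibitem[BM]{BM} T. Braden and R. MacPherson, \emph{From moment graphs to intersection cohomology}, Math. Ann. 321 (2001).
\bibitem[CK]{CK} S. Cautis and J. Kamnitzer, \emph{Quantum $K$-theoretic geometric Satake: the $SL_n$ case}, Compos. Math. 154 (2018).
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[CPS]{CPS} E. Cline, B. Parshall and L. Scott, \emph{Finite dimensional algebras and highest weight categories}, J. Reine Angew. Math. 391 (1988).
\bibitem[Eb]{Eb} J. N. Eberhardt, \emph{$K$-theory Soergel bimodules}, Bull. Lond. Math. Soc. 56 (2024).
\bibitem[El]{El} B. Elias, \emph{Quantum Satake in type $A$. Part I}, J. Comb. Algebra 1 (2017).
\bibitem[EV]{EV} P. Etingof and A. Varchenko, \emph{Dynamical Weyl groups and applications}, Adv. Math. 167 (2002).
\bibitem[Fi]{Fi} P. Fiebig, \emph{Sheaves on moment graphs and a generalization of Verma flags}, Adv. Math. 217 (2008).
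\bibitem[Ga]{Ga} D. Gaitsgory, \emph{A conjectural extension of the Kazhdan--Lusztig equivalence}, Publ. Res. Inst. Math. Sci. 57 (2021).
\bibitem[GR]{GR} V. Ginzburg and S. Riche, \emph{Differential operators on $G/U$ and the affine Grassmannian}, J. Inst. Math. Jussieu 14 (2015).
\bibitem[HLS]{HLS} M. Harada, G. Landweber and R. Sjamaar, \emph{Divided differences and the Weyl character formula in equivariant $K$-theory}, Math. Res. Lett. 17 (2010).
\bibitem[Jo]{Jo} A. Joseph, \emph{Quantum groups and their primitive ideals}, Springer, 1995.
\bibitem[JL]{JL} A. Joseph and G. Letzter, \emph{Verma module annihilators for quantized enveloping algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 28 (1995).
\bibitem[JMW]{JMW} D. Juteau, C. Mautner and G. Williamson, \emph{Parity sheaves and tilting modules}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[Ka1]{Ka} M. Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. 71 (1993).
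\bibitem[Ka2]{Ka2} M. Kashiwara, \emph{Global crystal bases of quantum groups}, Duke Math. J. 69 (1993).
\bibitem[Ko]{Ko} T. Kouno, \emph{Decomposition of tensor products of Demazure crystals}, J. Algebra 546 (2020).
\bibitem[LLM]{LLM} V. Lakshmibai, P. Littelmann and P. Magyar, \emph{Standard monomial theory for Bott--Samelson varieties}, Compos. Math. 130 (2002).
\bibitem[LSS]{LSS} T. Lam, A. Schilling and M. Shimozono, \emph{$K$-theory Schubert calculus of the affine Grassmannian}, Compos. Math. 146 (2010); arXiv:0901.1506.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[MR]{MR} C. Mautner and S. Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. 20 (2018).
\bibitem[RW]{RW} S. Riche and G. Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. IH\'ES 136 (2022).
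\bibitem[Ro]{Ro} R. Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).
\bibitem[Se]{Se} A. Sevostyanov, \emph{Regular nilpotent elements and quantum groups}, Comm. Math. Phys. 204 (1999).
\bibitem[So]{So} W. Soergel, \emph{Character formulas for tilting modules over Kac--Moody algebras}, Represent. Theory 2 (1998).
\bibitem[vdK]{vdK} W. van der Kallen, \emph{Longest weight vectors and excellent filtrations}, Math. Z. 201 (1989).
\bibitem[Wo]{Wo} D. Woodcock, \emph{Schur algebras and global bases: new proofs of old vanishing theorems}, J. Algebra 191 (1997).
\end{thebibliography}

\end{document}
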